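\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\LL}{\mathcal L}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[Galois groups of Dirichlet L-functions]
{Galois groups of Dirichlet L-functions over a fixed finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Galois group of the L-polynomial of a Dirichlet character of
prime conductor in $\FF_q[T]$, when $q$ is fixed and the degree $N$ of the
polynomial grows. We show that for almost all characters this group is the
alternating or the symmetric group on the $N$ zeros, provided $N$ is prime
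to $30$. For $q\geq 17$ it suffices that $N$ be odd. In these degrees the
splitting fields of any fixed number of random characters are as independent
as the alternating group allows. For the remaining $N$ the group is almost
always transitive, and can fail to contain $A_N$ only by preserving a
partition with at most six blocks or with blocks of size at most six.
\end{abstract}

\maketitle

\section{Introduction}

Let $\FF_q$ be a finite field of characteristic $p$, let $Q\in\FF_q[T]$ be a
prime (a monic irreducible polynomial) of degree $n$, and let $\chi$ be a
nontrivial Dirichlet character modulo $Q$. Its L-function is the polynomial
$$
\LL(u,\chi)=\sum_{f\text{ monic}}\chi(f)u^{\deg f}.
$$
Put $\lambda=1$ if $\chi$ is even, that is trivial on $\FF_q^\times$, and
$\lambda=0$ otherwise. By Weil's theorem \cite{Weil},
$$
\LL^*(u,\chi):=\frac{\LL(u,\chi)}{(1-u)^{\lambda}}=\prod_{j=1}^N(1-\gamma_ju),
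\qquad \gamma_j=\sqrt q\,e^{2\pi i\theta_j},
$$
where $N=n-1-\lambda$ and the angles $\theta_j$ are real. The coefficients of
$\LL^*$ lie in the cyclotomic field $\Q(\chi)$. We write
$\Gamma_\chi\subset S_N$ for its Galois group over that field.

We wish to determine $\Gamma_\chi$ for a typical character of large
conductor. This group governs the algebraic relations among the zeros.
When it is large the zeros are simple and the angles are linearly independent,
which is the hypothesis underlying the theory of Chebyshev's bias \cite{Cha}.

In the limit $q\to\infty$ both the statistics and the arithmetic of zeros are
controlled by monodromy. Katz and Sarnak \cite{KS} showed that the zeros of
zeta functions of curves of a given genus are then distributed like
eigenvalues of random matrices. Chavdarov \cite{Chavdarov} showed that in
families with large monodromy the Galois group is generically maximal.
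Kowalski \cite{Kow1,Kow2} made this quantitative, treated several curves at
once and deduced linear independence. Perret-Gentil \cite{PG} carried the
method over to families of characters. The sieve used in these quantitative results needs $q$ to be
very large in terms of the degree of the L-function.

Much less is known when $q$ is fixed and the degree grows, which is the true
analogue of the number field case. Faifman and Rudnick \cite{FR} proved that
the number of zeros of a hyperelliptic zeta function in a macroscopic or
mesoscopic arc has Gaussian fluctuations, and asked what happens at the scale of individual zeros.
Moments are now known for large fixed $q$ \cite{BDPW,MPPRW}. Koymans, Pagano
and Shusterman \cite{KPS} proved that, for suitable fixed $q$, almost all
imaginary quadratic L-functions are nonzero at the central point. Exceptions do
occur \cite{Li}.

Here we prove a theorem of Chavdarov's type with $q$ \emph{fixed}. Choose
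$Q$ uniformly among the primes of degree $n$, and $\chi$ uniformly among the
nontrivial characters modulo $Q$ of a given parity. Set
\begin{equation}\label{kappa}
\kappa=\lfloor 2+\log_q16\rfloor=
\begin{cases}6,&q=2,\\ 4,&q=3,4,\\ 3,&5\leq q\leq16,\\ 2,&q\geq17.\end{cases}
\end{equation}
We will show that if $N$ has no prime factor $\leq\kappa$, then
\begin{equation}\label{main}
\Prob\big(\Gamma_\chi=A_N\text{ or }S_N\big)=1-O\big((\log n)^{-1/5}\big).
\end{equation}
For arbitrary $N$, with the same probability, $\Gamma_\chi$ is transitive and
either contains $A_N$ or preserves a partition in which the number of blocks,
or their size, lies between $2$ and $\kappa$ (Theorem~\ref{main thm}).
In the degrees covered by \eqref{main}, the product of the L-functions of $\nu$ random
characters has Galois group containing $A_N^\nu$, for any fixed $\nu$
(Theorem~\ref{joint thm}), and almost always $1,\theta_1,\dots,\theta_N$ are
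linearly independent over $\Q$ (Corollary~\ref{LI}).

Instead of reducing modulo auxiliary primes, we work at the exponentially many
primes of $\Q(\chi)$ above $p$. There $\LL^*$ reduces to a special polynomial
of the Carlitz--Goss zeta function, evaluated at a root $\alpha$ of $Q$
\cite{GS}. If the relevant exponent is small, this reduction has degree in
$\alpha$ much less than $q^n$. It can then be studied by Weil's bound, which
produces long cycles in $\Gamma_\chi$. However, the reduction sees only the
zeros which are $p$-adic units, and within the range of Weil's bound these are
fewer than half of all the zeros.

To control the others we consider the product $\beta$ of the inverse roots of a
hypothetical factor. This cyclotomic integer is, up to a factor prime to $p$, a short combination of roots of
unity, and Frobenius fixes it up to a root of unity. Both observations are
classical; see Loxton \cite{Loxton} for the first and Turyn \cite{Turyn} for
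the second. We show that together they force $\alpha$ to satisfy one of a small
number of equations of low degree.

The restriction on $N$ in \eqref{main} comes from the range of Weil's bound,
and is presumably unnecessary. We do not decide between $A_N$ and $S_N$. The
method needs characters of large order, so it does not apply to hyperelliptic
curves. It also leaves open the question of \cite{FR} on the distribution of
zeros in the local regime.

\section{Background on L-functions and their reductions}

\subsection{Characters}
Throughout, $q=p^e$ is fixed, $n$ is large, and implied constants may depend on
$q$. Put $F=\FF_{q^n}$ and $m=q^n-1$. Fix an embedding of $\overline\Q$ in
$\overline\Q_p$, with valuation $v$ normalized by $v(q)=1$ and residue field
$\overline\FF_q$. A \emph{unit} means a number of valuation zero. Let $\omega$
be the Teichm\"uller character of $F^\times$.

For $\alpha\in F$ of degree $n$ over $\FF_q$ and $a\not\equiv0\pmod m$, the map
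$f\mapsto\omega(f(\alpha))^a$ is a nontrivial character modulo the minimal
polynomial $Q$ of $\alpha$. Each pair $(Q,\chi)$ arises from exactly $n$ pairs
$(\alpha,a\bmod m)$. We write $L_{\alpha,a}(u)$ for $\LL^*(u,\chi)$, and call
$r=\gcd(a,m)$ the \emph{index}. Then $\Q(\chi)=\Q(\mu_{m/r})$, and $\chi$ is
even exactly when $q-1$ divides $a$.

For given $\alpha$, the polynomials $L_{\alpha,a}$ of index $r$ are Galois
conjugate. So $\Gamma_\chi$ depends, as a permutation group, only on
$(\alpha,r)$. The inverse roots $\gamma$ of $L_{\alpha,a}$ are algebraic
integers, and those of $L_{\alpha,-a}$ are the numbers $\bar\gamma=q/\gamma$.

\subsection{Special polynomials}
For $a\geq1$ let $s(a)$ and $s_p(a)$ be the sums of the digits of $a$ in base
$q$ and in base $p$. Put
$$
S_j(a)=\sum_{\substack{f\text{ monic}\\ \deg f=j}}f^a\in\FF_q[T],\qquad
Z_a(u)=(1-u)^{-\lambda}\sum_{j\geq0}S_j(a)u^j,
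$$
where $\lambda=1$ if $q-1$ divides $a$, and $\lambda=0$ otherwise. With
$t_i=T^{q^i}$ and $a=\sum a_iq^i$ we have $f^a=\prod f(t_i)^{a_i}$, which has
degree at most $s(a)$ in the coefficients of $f$. The sum of a monomial over
$\FF_q^j$ vanishes unless each exponent is a positive multiple of $q-1$. Hence
$S_j(a)=0$ for $j>s(a)/(q-1)$. The same fact gives $\sum_jS_j(a)=0$ when
$\lambda=1$. So $Z_a$ is a polynomial, and
\begin{equation}\label{degree}
\deg_u Z_a\leq \frac{s(a)}{q-1},\qquad Z_a=1\ \text{ if } s(a)\leq q-1.
\end{equation}
We use three further facts.
\begin{enumerate}
\item[(Z1)] The reduction of $L_{\alpha,a}$ is $Z_a|_{T=\alpha}$. Thus the
inverse roots of $L_{\alpha,a}$ which are units reduce to the inverse roots of
$Z_a|_{T=\alpha}$.
\item[(Z2)] If $\pi$ is a prime of degree $d$ and $a\equiv q^ia'\pmod{q^d-1}$,
then $Z_a\bmod\pi$ is obtained from $Z_{a'}\bmod\pi$ by raising the coefficients
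to the power $q^i$.
\item[(Z3)] The roots of $Z_a$ are simple and lie in $\FF_q((1/T))$.
\end{enumerate}
The first two are immediate, and the third is Sheats' theorem
\cite[Theorem 1.1]{Sheats}.

If $h=\deg_uZ_a$, put $F_a(x)=x^hZ_a(1/x)$. The roots of this monic polynomial
are integral over $\FF_q[T]$. They have absolute value at most $|T|^a$ at
infinity, since $\deg S_j(a)\leq ja$. The product $D_a$ of the discriminant and
the constant term of $F_a$ is therefore a nonzero polynomial of degree at most
$h^2a$. We will often use that, for large $d$, a nonzero polynomial of degree
less than $q^d/2$ cannot be divisible by all primes of degree $d$.

\subsection{Exponents of a given type}
Let $1\leq b_0\leq q-1$. We say that $b$ has \emph{type} $(J,b_0)$ if
$$
b=\tilde b+(q-1)\sum_{i\in I}q^i,\qquad \#I=J,\qquad s(\tilde b)=b_0,
$$
where the digits $\tilde b_j$ of $\tilde b$ vanish for $j\in I$.

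\begin{lem}\label{lem:lead}
If $b$ has type $(J,b_0)$, then $Z_b$ has degree $J$ and leading coefficient
\begin{equation}\label{lead}
\pm\prod_{\substack{i,i'\in I\\ i<i'}}(t_{i'}-t_i)^{q-1}
\prod_{i\in I}\prod_{j\notin I}(t_j-t_i)^{\tilde b_j}.
\end{equation}
\end{lem}

\begin{proof}
We have $s(b)=(q-1)J+b_0$, so the last power sum which can be nonzero is
$S_{J+\lambda}(b)$. Let $g=c_0+\dots+c_JT^J$ have indeterminate coefficients.
Summing monomials as above shows that $\pm S_{J+\lambda}(b)$ is the coefficient
of $(c_0\cdots c_J)^{q-1}$ in the form
$$
c_J^{\,q-1-b_0}\prod_{i\in I}g(t_i)^{q-1}\prod_{j\notin I}g(t_j)^{\tilde b_j}.
$$
We may compute modulo the ideal $(c_0^q,\dots,c_J^q)$, which contains the $q$-th
power of every linear form. By interpolation, $g(t_j)$ equals
$c_J\prod_{i\in I}(t_j-t_i)$ plus a combination of the $g(t_i)$, $i\in I$. So the
form is congruent to $\big(c_J\prod_Ig(t_i)\big)^{q-1}$ times the double product
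in \eqref{lead}.

The top graded piece of the quotient ring is a line, on which
$\operatorname{GL}_{J+1}$ acts by $\det^{q-1}$, as one sees on diagonal matrices
(compare \cite{Glynn}). The determinant of the linear forms $c_J$ and $g(t_i)$ is
a Vandermonde determinant, and \eqref{lead} follows.
\end{proof}

\begin{lem}\label{lem:ordinary}
Suppose that $b<m$ has type $(J,b_0)$ and that $s_p(\tilde b)=s_p(b_0)$. Then
exactly $J$ inverse roots of $L_{\alpha,b}$ are units, and the others have
valuation $1$.
\end{lem}

\begin{proof}
The conjugates $\alpha^{q^i}$, $0\leq i<n$, are distinct, so the first claim
follows from (Z1) and \eqref{lead}.

The monic $f$ of degree $n-1$ correspond to the elements $x=f(\alpha)/Q'(\alpha)$
of trace $1$. So the leading coefficient of $L_{\alpha,-b}$ is a root of unity
times $\sum_{\Tr x=1}\omega(x)^{-b}$. This sum is the Gauss sum of $\omega^{-b}$
over $F$, divided by the Gauss sum of $\omega^{-b_0}$ over $\FF_q$ if $b_0<q-1$,
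and by $-q$ if $b_0=q-1$. By Stickelberger's theorem \cite[\S6.2]{Washington}
its valuation is
$$
\frac{s_p(b)-s_p(b_0)}{e(p-1)}=J.
$$
Hence $\sum v(q/\gamma)=J$, where $\gamma$ runs over the inverse roots of
$L_{\alpha,b}$. All terms are nonnegative, and the $J$ units already contribute $J$.
\end{proof}

\section{The determinant of a factor}

For $1\leq k<n$, let $\mathcal B_k$ be the set of $\alpha\in F$ of degree $n$ with
the following property: for some $a$ of index $r\leq\exp(n^{1/3})$, the polynomial
$L_{\alpha,a}$ has a factor of degree $k$ over $\Q(\mu_{m/r})$ all of whose inverse
roots are units.

\begin{prop}\label{prop:factor}
We have $\#\mathcal B_k\leq q^{k+O(n/(\log n)^{1/3})}$, uniformly in $k$.
\end{prop}

It suffices to prove the bound for each $r$ separately. Let $w\ll n/\log n$ be the
number of prime factors of $m$. Put $M=4^wq^k$, and fix an integer
$y\asymp n/\log n$ with $rM\leq q^{k+y}$.

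\subsection{Special exponents}
Let $\zeta$ be a root of unity of order $m/r$. For $t$ prime to $m/r$ let
$\sigma_t$ be the automorphism of $\Q(\zeta)$ sending $\zeta$ to $\zeta^t$. Conjugating
the given factor, we obtain a factor of $L_{\alpha,r}$. Let $\beta\in\Z[\zeta]$ be the
product of its inverse roots. All conjugates of $\beta$ have absolute value $q^{k/2}$.

Call a positive integer $a=rt$ \emph{special} if $t$ is prime to $m/r$ and
$\sigma_t\beta$ is a unit. In that case let $E(a)$ be the reduction of
$\sigma_t\beta$. By hypothesis there is a special exponent.

\begin{lem}\label{lem:special}
\begin{enumerate}
\item[i)] If $a$ is special, then $E(a)$ is a product of $k$ of the inverse roots of
$Z_a|_{T=\alpha}$. In particular $s(a)\geq(q-1)k$.
\item[ii)] If the $a_i$ are special and $\sum n_ia_i=0$ with $n_i\in\Z$, then
$\prod E(a_i)^{2(p-1)n_i}=1$.
\item[iii)] If an arithmetic progression of multiples of $r$ contains a special
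exponent, then there is one among any $M$ consecutive positive terms.
\end{enumerate}
\end{lem}

\begin{proof}
Part i) follows from (Z1) and \eqref{degree}.

Since $\beta\bar\beta=q^k$, the ideal $(\beta)$ is a product of primes above $p$, each of which is
fixed by $\sigma_p$. So $\xi=\sigma_p\beta/\beta$ is an algebraic integer whose conjugates all
have absolute value $1$. Hence $\xi$ is a root of unity, and $\xi^2$ is a power of
$\zeta$. Apply $\sigma_t$ and reduce. This gives $E(rt)^{2(p-1)}=z^t$, where $z$ is
the reduction of $\xi^2$, which proves ii).

For iii), lift $\beta$ to the ring $\Z[X]/(X^{m/r}-1)$ and multiply the lift by
$\prod_\ell(1-X^{m/(r\ell)})$, where $\ell$ runs over the primes dividing $m/r$. Write the result as $\sum c_jX^j$ and
put $\phi(t)=\sum c_j\zeta^{jt}$. If $t$ is not prime to $m/r$, then $\phi(t)=0$.
Otherwise $\phi(t)$ is $\sigma_t\beta$ times a unit of complex absolute value at most
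$2^w$. By Parseval's identity $\sum c_j^2\leq M$, so at most $M$ of the integers $c_j$
are nonzero.

Along any progression, the reduction of $\phi(t)$ is thus a sum of at most $M$
geometric sequences with nonzero ratios. It vanishes identically if it vanishes at $M$
consecutive terms. Finally, it is nonzero exactly when $rt$ is special.
\end{proof}

\subsection{An equation for $\alpha$}

\begin{lem}\label{lem:count}
Let $R\geq2$, let $a_1,\dots,a_R\leq A$ be positive integers, and put
$h_i=\deg_uZ_{a_i}$. Suppose that for each $i\geq2$ there is a prime $\pi_i$ such that
$Z_{a_i}\bmod\pi_i$ has degree less than $k$, while $Z_{a_j}\bmod\pi_i$ has degree
$h_j$ for all $j<i$. Then the number of $\alpha$ admitting a factor for which all the
$a_i$ are special is at most
$$
2pk\,(RA)^{1+1/(R-1)}\prod_{i=1}^R\binom{h_i}{k}.
$$
\end{lem}

\begin{proof}
By Siegel's lemma there is a nontrivial relation $\sum n_ia_i=0$ with
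$|n_i|\leq(RA)^{1/(R-1)}$. Put $m_i=2(p-1)n_i$ and consider
$$
\Phi=\prod_{(E_1,\dots,E_R)}\Big(\prod_{m_i>0}E_i^{m_i}-\prod_{m_i<0}E_i^{-m_i}\Big),
$$
where $E_i$ runs over the $\binom{h_i}{k}$ products of $k$ distinct roots of $F_{a_i}$.
By symmetry $\Phi\in\FF_q[T]$. Its degree is at most the stated bound, by the estimate
for the roots at infinity. By parts i) and ii) of Lemma~\ref{lem:special}, every
$\alpha$ being counted is a root of $\Phi$.

It remains to see that $\Phi\neq0$. Let $i$ be the largest index with $n_i\neq0$, so
that $i\geq2$, and take a place above $\pi_i$. Fewer than $k$ roots of $F_{a_i}$ are
invertible there, so every $E_i$ vanishes there. Every $E_j$ with $j<i$ is invertible
there. In each factor of $\Phi$, exactly one of the two terms therefore vanishes at this place.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:factor} for $k<15qy$}
By Lemma~\ref{lem:special} iii) there is a special $a_1\leq q^{k+y}$. Choose $d$
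prime to $n$ with $k+2y<d\leq k+3y$, and choose $b_0\equiv a_1\pmod{q-1}$ with
$1\leq b_0\leq q-1$. As $\gcd(q^d-1,m)=q-1$, there is a positive integer congruent to
$a_1$ modulo $m$ and to $b_0$ modulo $q^d-1$, and it is special. Applying iii) again,
we find a special $a_2\leq q^{k+y+d}$ with $a_2\equiv b_0\pmod{q^d-1}$.

By (Z2) and \eqref{degree}, $Z_{a_2}\equiv1$ modulo every prime of degree $d$. One of
these primes does not divide $D_{a_1}$, so Lemma~\ref{lem:count} applies with $R=2$.
The number of pairs $(a_1,a_2)$ and the bound of that lemma are both $q^{O(y)}$.

\subsection{Proof of Proposition~\ref{prop:factor} for $k\geq15qy$}
Put
$$
R=\lfloor\sqrt{\log n}\rfloor,\qquad H=2qy,\qquad B=\sum_{x=0}^{H-1}q^{7x},\qquad
P_i=k+y+8Hi.
$$
By Lemma~\ref{lem:special} iii), for each $1\leq i\leq R$ there is a special exponent
$$
a_i=c_i+q^{P_i}B,\qquad 0\leq c_i<q^{k+y}.
$$
By part i) of that lemma $s(c_i)\geq(q-1)k-H$, so nearly all digits of $c_i$ equal $q-1$:
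\begin{equation}\label{defect}
s(q^{k+y}-1-c_i)\leq(q-1)y+H.
\end{equation}
This leaves $\exp(O(y\log\log n))$ possibilities for $c_i$. Since $h_i\leq k+y+H$, we
also have $\binom{h_i}{k}\leq\exp(O(y\log\log n))$.

We claim that for each $i$ there is $0\leq j\leq6$ with
\begin{equation}\label{drop}
s(c_i+q^jB)<(q-1)k.
\end{equation}
Call a position below $k+y$ \emph{defective} if the digit of $c_i$ there is not
$q-1$. Add $q^jB$ to $c_i$, and consider the $H$ blocks of seven positions which begin at the
nonzero digits of $q^jB$. They all lie below $k+y$. In each block, every position before the first
defective one produces a carry. So a defective position at offset $o\in\{0,\dots,6\}$
in its block costs at most $7-o$ carries, which is $4$ on average over $j$. By
\eqref{defect}, some $j$ produces at least $7H-4((q-1)y+H)$ carries. Each carry lowers
the digit sum by $q-1$, and therefore
$$
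\frac{s(c_i+q^jB)}{q-1}\leq k+y+H-\big(3H-4(q-1)y\big)=k-3y.
$$
This proves \eqref{drop}.

Put $d=P_i-j$, so that $a_i\equiv c_i+q^jB\pmod{q^d-1}$. By (Z2), \eqref{degree} and
\eqref{drop}, $Z_{a_i}$ has degree less than $k$ modulo every prime of degree $d$. For
$i'<i$ we have $a_{i'}<q^{P_i-H}$. So one of these primes divides none of the
$D_{a_{i'}}$, and Lemma~\ref{lem:count} applies with $A=q^{k+O(Ry)}$. Summing over the
$c_i$, the number of $\alpha$ is at most
$$
q^k\exp\Big(O\big(Ry\log\log n+n/R\big)\Big)\leq q^{k+O(n/(\log n)^{1/3})}. \qed
$$

\section{Exponents with prescribed digits}

By \eqref{kappa} we may fix a real number $\tau$ with
\begin{equation}\label{tau}
\frac1{\kappa+1}<\tau<\frac1{2+\log_q16}\leq\frac1\kappa .
\end{equation}
We then fix $\epsilon>0$, small in terms of $q$ and $\tau$. Let $\mathcal P$ be a set of
integers prime to $n$ in the interval $[(\tau+2\epsilon)n,(\tau+3\epsilon)n]$, no two of
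them consecutive, with $\#\mathcal P\gg\varphi(n)$.

In this section and the next, $r\leq\exp(n^{1/3})$ is a divisor of $m$, and $J$ is a
\emph{prime} number with $n^{0.96}\leq J\leq(\tau+\epsilon)n$. Put
$b_0=\gcd(r,q-1)$ and $Y=\lfloor n^{0.95}\rfloor$. For $P\in\mathcal P$, a subset
$I_0\subset\{3,\dots,Y-3\}$ and $1\leq j\leq q-1$, set
\begin{equation}\label{b}
\begin{gathered}
I=I_0\cup\{Y,\dots,J-1\}\cup\{P+i:\ 0\leq i<Y,\ i\notin I_0\},\\
b=1+(b_0-1)q^{J+j}+(q-1)\sum_{i\in I}q^i.
\end{gathered}
\end{equation}
Then $b<q^{P+Y}$, and $b$ has type $(J,b_0)$. As $p\nmid b_0$, it satisfies the
hypotheses of Lemma~\ref{lem:ordinary}.

\subsection{Prescribing the index}

\begin{lem}\label{lem:sieve}
For each $P\in\mathcal P$ one can choose $I_0$ and $j$ so that $\gcd(b,m)=r$.
\end{lem}

\begin{proof}
Write $b=b^*-Dz$, where $D=(q-1)(q^P-1)$, $z=\sum_{i\in I_0}q^i$, and $b^*$ does not depend on $I_0$.
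Since $P$ is prime to $n$, $\gcd(D,m)$ divides $(q-1)^2$. For each prime $\ell\mid m$
we need $\gcd(b,m)$ and $r$ to have the same $\ell$-part. This is a condition on $z$
modulo $\ell r_\ell$, where $r_\ell$ is the $\ell$-part of $r$.

We first check that each condition can be met. If $\ell\nmid q-1$, then $\ell\nmid D$
and this is clear. If $\ell\mid q-1$ and $\ell\nmid b_0$, then $\ell$ divides neither $r$
nor $b\equiv b_0\pmod{q-1}$. For $\ell\mid b_0$, take $a\equiv b_0\pmod{q-1}$ of index
$r$. Modulo $q-1$, the integer $(b^*-b_0)/(q-1)$ is $(b_0-1)j$ plus a constant. So we may
choose $j$ with $b^*\equiv a$ modulo the $\ell$-part of $(q-1)^2$, for all $\ell\mid b_0$
at once. Then $b^*-Dz\equiv a$ is soluble modulo the $\ell$-part of $m$.

Let $W=\prod\ell r_\ell$, over the primes $\ell\mid m$ which divide $r(q-1)$ or are at most
$n^{1/3}$. Then $W\leq\exp(O(n^{1/3}))$. Fix a class $z_0$ modulo $W$ meeting the
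conditions at these primes. Each remaining $\ell$ excludes one class modulo $\ell$.

Now choose $I_0$ uniformly at random, and argue as in \cite{CDG}. Let
$W'\leq\exp(2n^{0.4})$ be prime to $q$, and let $W'\nmid h$. Among any
$\lceil\log_qW'\rceil+1$ consecutive values of $i$, there is one for which $hq^i/W'$ is at
distance at least $1/(2q)$ from $\Z$. So the Fourier coefficient
$\prod_i|\cos(\pi hq^i/W')|$ is $O(e^{-\sqrt n})$, and $z$ lies in each class modulo
$W'$ with probability $(1+o(1))/W'$.

Thus $z\equiv z_0\pmod W$ has probability $(1+o(1))/W$. From this, a remaining prime
$\ell\leq\exp(n^{0.4})$ removes at most $2/(W\ell)$. For each $d\mid n$ there are $O(d)$
primes modulo which $q$ has order $d$, and they are all $\equiv1\pmod d$. Hence
$$
\sum_{\ell\mid m,\ \ell>n^{1/3}}\frac1\ell\ll
\sum_{d\mid n}\min\Big(\frac d{n^{1/3}},\frac{\log2d}d\Big)=o(1).
$$
For $\ell>\exp(n^{0.4})$, fix all but the lowest $\lfloor n^{0.4}/\log q\rfloor$ free digits.
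Different choices of those digits give different classes modulo $\ell$. So the $O(n)$ primes
of this size together remove $o(1/W)$. Some $I_0$ therefore meets all the conditions.
\end{proof}

Fix such a choice for each $P$, and call the resulting exponent $b_P$.

\subsection{The Galois groups of the special polynomials}

\begin{lem}\label{lem:SJ}
Over $\overline\FF_q(T)$, each $F_{b_P}$ has Galois group $S_J$, and for $P'\neq P$ the
product $F_{b_P}F_{b_{P'}}$ has Galois group $S_J\times S_J$.
\end{lem}

\begin{proof}
Write $b=b_P$. A prime $\pi$ of degree $d$ divides $t_i-t_{i'}$ exactly when
$i\equiv i'\pmod d$, and it then divides it only once if $i'=0<i$.

First let $\pi$ have degree $P$. Modulo $P$ the set $I$ maps bijectively onto
$\{0,\dots,J-1\}$. So the only factor of \eqref{lead} divisible by $\pi$ is $t_0-t_P$, and $\pi$ exactly
divides the constant term of $F_b$. Also
$$
b\equiv q^J+(b_0-1)q^{J+j}\pmod{q^P-1},
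$$
and the right side has digit sum $b_0$. By (Z2) and \eqref{degree}, $F_b\equiv x^J\pmod\pi$.
Thus $F_b$ is Eisenstein at $\pi$, and its Galois group is transitive.

Next put $d=P+Y-2$. The two largest elements of $I$ are $d$ and $d+1$, and the others lie
in $[3,d)$. Every prime of degree $d$ exactly divides \eqref{lead}, through the factor
$t_0-t_d$. Modulo $q^d-1$ we have
$$
b\equiv b^-:=q^2+(b_0-1)q^{J+j}+(q-1)\sum_{i\in I\setminus\{d,d+1\}}q^i,
$$
and $b^-$ has type $(J-2,b_0)$. Let $b'=b_{P'}$ with $P'<P$, if there is such a $P'$.
Since $P'\leq P-2$, both $b^-$ and $b'$ are less than $q^d$. Both have a run of at least
$\epsilon n/2$ zero digits starting at position $J+q$. Rotating their $d$ digits cyclically gives
exponents $c,c'<q^{d-\epsilon n/2}$ of the same types as $b^-$ and $b'$.

Choose a prime $\pi$ of degree $d$ not dividing $D_cD_{c'}$. By (Z2) and
Lemma~\ref{lem:lead}, $F_{b'}$ is separable modulo $\pi$, while $F_b\bmod\pi$ is $x^2$ times a
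separable polynomial prime to $x$. By Hensel's lemma, $F_b$ is locally the product of an Eisenstein
quadratic, which is separable by (Z3), and a polynomial with unramified splitting field. So
inertia at $\pi$ acts as a transposition on the roots of $F_b$, and trivially on those of
$F_{b'}$.

A transitive group of prime degree $J$ containing a transposition is $S_J$. The subgroup
fixing the roots of $F_{b'}$ maps onto a normal subgroup of this $S_J$ which contains a
transposition, hence onto all of it.
\end{proof}

\section{Averaging over the modulus}

Let $\mathcal I$ be a nonempty set of integers $\ell\leq J$ with $\ell>J/2$ and
$\ell\geq J-\epsilon n$. Put $\mu=\sum_{\ell\in\mathcal I}1/\ell$.

\begin{prop}\label{prop:cheb}
For all but $O\big(q^n/(\mu\varphi(n))\big)$ elements $\alpha\in F$, there is
$P\in\mathcal P$ such that $Z_{b_P}|_{T=\alpha}$ is separable of degree $J$ and has an
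irreducible factor over $F$ whose degree lies in $\mathcal I$.
\end{prop}

\begin{proof}
Let $\psi$ be the indicator function of the permutations in $S_J$ having a cycle with length
in $\mathcal I$. There is at most one such cycle, so $\psi$ has mean $\mu$. The indicator of the
$\ell$-cycles in $S_\ell$ is $\frac1\ell\sum_i(-1)^i\operatorname{tr}\Lambda^i$, where
$\Lambda^i$ is the $i$-th exterior power of the standard representation. Inducing from
$S_\ell\times S_{J-\ell}$, we get an expansion in irreducible characters
$\psi=\sum\hat\psi(\rho)\operatorname{tr}\rho$ with
\begin{equation}\label{norm}
\sum_\rho|\hat\psi(\rho)|\dim\rho\leq\sum_{\ell\in\mathcal I}\binom J\ell2^\ell
\leq2^{(\tau+\epsilon')n},
\end{equation}
where $\epsilon'\to0$ as $\epsilon\to0$.

Consider the splitting field of $F_{b_P}F_{b_{P'}}$ over $\FF_q(T)$, for $P\neq P'$. By
Lemma~\ref{lem:SJ} it is regular with group $S_J\times S_J$, and by (Z3) it is unramified at
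infinity. Adjoining the roots one at a time shows that its different divides
$D=D_{b_P}D_{b_{P'}}$, a polynomial of degree at most $q^{(\tau+4\epsilon)n}$. If $G_i$ are the
ramification groups above a prime $\pi$, the conductor exponent of a representation $\rho$ is at most
$$
\dim\rho\sum_{G_i\neq1}\frac{|G_i|}{|G_0|}\leq2\dim\rho\sum_{i\geq0}\frac{|G_i|-1}{|G_0|}
\leq2\dim\rho\cdot\operatorname{ord}_\pi D.
$$
For nontrivial irreducible $\rho$, the Riemann Hypothesis for Artin L-functions \cite{Weil}
therefore gives
\begin{equation}\label{weil}
\sum_{\alpha\in F,\ D(\alpha)\neq0}\operatorname{tr}\rho(\operatorname{Frob}_\alpha)
\ll\dim\rho\cdot q^{(1/2+\tau+4\epsilon)n}.
\end{equation}
Here $\operatorname{Frob}_\alpha$ is the Frobenius class of $\alpha$ as a point over $F$. The same bound
holds for a single $F_{b_P}$.

Let $X_P(\alpha)$ be $\psi$ evaluated at the Frobenius class for $F_{b_P}$, and $0$ if
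$D_{b_P}(\alpha)=0$. By \eqref{tau} we have $\tau(1+\log_q4)<1/2$. So for small $\epsilon$ there is
$\delta>0$ such that, by \eqref{norm} and \eqref{weil}, the averages over $\alpha\in F$ satisfy
$$
\langle X_P\rangle=\mu+O(q^{-\delta n}),\qquad
\langle X_PX_{P'}\rangle=\mu^2+O(q^{-\delta n})\quad(P\neq P').
$$
Thus $\sum_PX_P$ has mean $\sim\mu\#\mathcal P$ and variance $O(\mu\#\mathcal P)$. Chebyshev's
inequality completes the proof.
\end{proof}

Fix an element $\mathfrak f\in\Gal(\overline\Q/\Q(\mu_m))$ which preserves $v$ and acts on the residue
field as $x\mapsto x^{q^n}$. By (Z1) and Lemma~\ref{lem:ordinary} we obtain:

\begin{cor}\label{cor:cycle}
For all but $O\big(q^n/(\mu\varphi(n))\big)$ elements $\alpha$ of degree $n$, there is $b$ of index
$r$ with the following properties. Exactly $J$ inverse roots of $L_{\alpha,b}$ are units, and these
are distinct. The others have valuation $1$. On the $J$ units, $\mathfrak f$ has a cycle whose
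length lies in $\mathcal I$.
\end{cor}

\section{Conclusion}

We can now prove the results stated in the introduction. A positive proportion of the characters
have each parity that occurs, so exceptional sets may be estimated among all characters.

\begin{thm}\label{main thm}
Fix $q$, and let $\kappa$ be as in \eqref{kappa}. For all but a proportion
$O((\log n)^{-1/5})$ of the pairs $(Q,\chi)$, with $Q$ a prime of degree $n$ and $\chi$ a nontrivial
character modulo $Q$, the polynomial $\LL^*(u,\chi)$ is irreducible over $\Q(\chi)$ and one of the
following holds:
\begin{enumerate}
\item[i)] $\Gamma_\chi$ contains $A_N$;
\item[ii)] $\Gamma_\chi$ preserves a partition of the zeros into blocks of equal size, where the number of
blocks or their size lies between $2$ and $\kappa$.
\end{enumerate}
In particular, \eqref{main} holds when $N$ has no prime factor $\leq\kappa$.
\end{thm}

We use the following theorem of Jordan and Manning \cite[Theorem 13.10]{Wielandt}. There is an
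absolute constant $C$ such that a primitive subgroup of $S_N$ contains $A_N$, provided it contains an
element of prime order $\ell>C$ with at most six cycles of length $\ell$ and more than $C$ fixed
points.

\begin{proof}
The average of $\log\gcd(a,m)$ over $a$ modulo $m$ is
$$
\sum_{\ell^i\mid m}\frac{\log\ell}{\ell^i}\ll\log\log m\ll\log n.
$$
So the index exceeds $\exp(n^{1/3})$ for a proportion $O(n^{-1/3}\log n)$ of the characters. We fix an
index $r\leq\exp(n^{1/3})$ and bound the proportion of exceptional $\alpha$.

\emph{Transitivity.} Put $\eta=(\log n)^{-1/4}$. Apply Corollary~\ref{cor:cycle} with a prime
$J\in[\eta n,2\eta n]$ and $\mathcal I=\{J\}$. The exceptional proportion is
$\ll\eta n/\varphi(n)\ll\eta\log\log n$. For the other $\alpha$, the $J$ unit inverse roots of $L_{\alpha,b}$ are
permuted cyclically by $\mathfrak f$. So they belong to a single irreducible factor $L_0$ over
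$\Q(\mu_{m/r})$.

Suppose that $L_1=L_{\alpha,b}/L_0$ has degree $k\geq1$. Then $k\leq(1-\eta)n$, and all inverse roots
$\gamma$ of $L_1$ have valuation $1$. The complex conjugate of $L_1$ is a factor of $L_{\alpha,-b}$ whose
inverse roots $q/\gamma$ are all units. Hence $\alpha\in\mathcal B_k$. By
Proposition~\ref{prop:factor} there are at most $q^{(1-\eta/2)n}$ such $\alpha$ in all.

\emph{A long cycle.} Apply Corollary~\ref{cor:cycle} again, with a prime $J$ between
$(\tau+\epsilon/2)n$ and $(\tau+\epsilon)n$, and with $\mathcal I$ the set of primes in $(\tau n,J]$. Now
$\mu\gg1/\log n$, so the exceptional proportion is $O(\log n/\varphi(n))$. For the other $\alpha$, the group $\Gamma_\chi$ contains
an element of prime order $\ell\in\mathcal I$. By \eqref{tau}, and since $\epsilon$ is small,
$$
N<(\kappa+1)\ell,\qquad N-\kappa\ell\gg n.
$$
This element has at most $\kappa\leq6$ cycles of length $\ell$, and has $\gg n$ fixed points. If
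$\Gamma_\chi$ is primitive, then i) holds by the theorem of Jordan and Manning. If not, take a nontrivial
system of blocks. An element of prime order $\ell$ can preserve it only if the number of blocks or their
size is at least $\ell$. The other quantity is then at most $N/\ell<\kappa+1$, which gives ii).
\end{proof}

\subsection{Several characters}

\begin{thm}\label{joint thm}
Fix $q$, a parity and an integer $\nu\geq1$. Let $n\to\infty$ through values for which $N$ has no prime
factor $\leq\kappa$. Choose a prime $Q$ of degree $n$, and then nontrivial characters $\chi_1,\dots,\chi_\nu$ modulo
$Q$ of the given parity, uniformly and independently. With probability tending to $1$, the Galois group
of $\prod_i\LL^*(u,\chi_i)$ over $\Q(\mu_m)$ contains $A_N^\nu$.
\end{thm}

\begin{proof}
Let $\Omega$ be the maximal solvable extension of $\Q$. We may restrict to characters with
$\Gamma_\chi\supset A_N$, whose Galois group over $\Omega$ is $A_N$. Call two of them \emph{linked} if their
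L-functions have the same splitting field over $\Omega$. This equivalence relation is preserved by
Galois conjugation. As $A_N$ is simple and nonabelian, Goursat's lemma shows that pairwise unlinked characters have joint Galois
group $A_N^\nu$ over $\Omega$. So it suffices to show that $\chi_1$ and $\chi_2$ are linked with
probability $o(1)$.

For $N>6$ every automorphism of $A_N$ comes from $S_N$, and $A_N$ has trivial centralizer in $S_N$. So for
linked characters there is a unique bijection between their zeros which commutes with
$\Gal(\overline\Q/\Omega)$. Being unique, it also commutes with $\Gal(\overline\Q/\Q(\mu_m))$. In particular,
$\mathfrak f$ has the same cycle type on both sets of zeros.

Fix $t\geq1$. Split the primes in $(\tau n,J]$, with $J$ as in the second step above, into $t$ sets each having
$\mu\gg_t1/\log n$. Apply Corollary~\ref{cor:cycle} to each set. With probability $1-o(1)$ we obtain
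$t$ conjugates of $\chi_1$ on whose zeros $\mathfrak f$ has cycles of $t$ different lengths, all exceeding
$N/(\kappa+1)$. A permutation in $S_N$ has at most $\kappa$ such cycles, so at most $\kappa$ of these
conjugates lie in any one class.

The conjugates of $\chi_1$ therefore fall into at least $t/\kappa$ classes, which have equal size. Whatever
$\chi_2$ is, the proportion of them linked to $\chi_2$ is at most $\kappa/t$. Letting $t\to\infty$ proves the
theorem.
\end{proof}

\subsection{Independence of the angles}

\begin{cor}\label{LI}
If $N$ has no prime factor $\leq\kappa$, then with probability $1-O((\log n)^{-1/5})$ the numbers
$1,\theta_1,\dots,\theta_N$ are linearly independent over $\Q$.
\end{cor}

\begin{proof}
A linear relation gives $\prod(\gamma_j^2/q)^{n_j}=1$ with integers $n_j$ not all zero. The existence of such a relation is
invariant under Galois conjugation, so we may work with the polynomial $L_{\alpha,b}$ used for transitivity
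in the proof of Theorem~\ref{main thm}. It has $J$ inverse roots of valuation $0$, with $0<J<N/2$, and the
rest have valuation $1$. Apply elements of $A_N$ to the relation and take valuations. This gives
$$
\sum_{j=1}^Nn_j=2\sum_{j\in U}n_j\qquad\text{for every set $U$ of $J$ indices.}
$$
Hence all the $n_j$ are equal, and then they vanish because $N\neq2J$.
\end{proof}

For such a character, the explicit formula and the Kronecker--Weyl theorem determine the distribution of
$$
q^{-k/2}\sum_{\deg f=k}\Lambda(f)\chi(f)=-\sum_{j=1}^Ne^{2\pi ik\theta_j}-\lambda q^{-k/2}
$$
as $k$ varies, where $\Lambda$ is the von Mangoldt function. The limit law is that of a sum of $N$ independent points on the unit circle. In
particular, the constant $N$ in Weil's bound for these sums is best possible.

\begin{thebibliography}{99}

\bibitem{BDPW} J. Bergstr\"om, A. Diaconu, D. Petersen and C. Westerland,
\emph{Hyperelliptic curves, the scanning map, and moments of families of quadratic L-functions},
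arXiv:2302.07664.

\bibitem{Cha} B. Cha, \emph{Chebyshev's bias in function fields}, Compos. Math. 144 (2008), 1351--1374.

\bibitem{Chavdarov} N. Chavdarov, \emph{The generic irreducibility of the numerator of the zeta function in
a family of curves with large monodromy}, Duke Math. J. 87 (1997), 151--180.

\bibitem{CDG} F. Chung, P. Diaconis and R. Graham, \emph{Random walks arising in random number generation},
Ann. Probab. 15 (1987), 1148--1165.

\bibitem{FR} D. Faifman and Z. Rudnick, \emph{Statistics of the zeros of zeta functions in families of
hyperelliptic curves over a finite field}, Compos. Math. 146 (2010), 81--101.

\bibitem{Glynn} D. Glynn, \emph{The modular counterparts of Cayley's hyperdeterminants}, Bull. Austral.
Math. Soc. 57 (1998), 479--492.

\bibitem{GS} D. Goss and W. Sinnott, \emph{Class-groups of function fields}, Duke Math. J. 52 (1985),
507--516.

\bibitem{KS} N. Katz and P. Sarnak, \emph{Random matrices, Frobenius eigenvalues, and monodromy}, AMS
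Colloquium Publications 45, 1999.

\bibitem{Kow1} E. Kowalski, \emph{The large sieve, monodromy and zeta functions of curves}, J. Reine Angew.
Math. 601 (2006), 29--69.

\bibitem{Kow2} E. Kowalski, \emph{The large sieve, monodromy and zeta functions of algebraic curves, II:
independence of the zeros}, Int. Math. Res. Not. (2008); arXiv:0807.2118.

\bibitem{KPS} P. Koymans, C. Pagano and M. Shusterman, \emph{Chowla's non-vanishing conjecture over
$\FF_q(T)$}, arXiv:2609.11855.

\bibitem{Li} W. Li, \emph{Vanishing of hyperelliptic L-functions at the central point}, J. Number Theory 191
(2018), 85--103.

\bibitem{Loxton} J. Loxton, \emph{On the maximum modulus of cyclotomic integers}, Acta Arith. 22 (1972),
69--85.

\bibitem{MPPRW} J. Miller, P. Patzt, D. Petersen and O. Randal-Williams, \emph{Uniform twisted homological
stability}, arXiv:2402.00354.

\bibitem{PG} C. Perret-Gentil, \emph{Roots of L-functions of characters over function fields, generic linear
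independence and biases}, Algebra Number Theory 14 (2020), 1291--1329.

\bibitem{Sheats} J. Sheats, \emph{The Riemann hypothesis for the Goss zeta function for $\FF_q[T]$},
J. Number Theory 71 (1998), 121--157.

\bibitem{Turyn} R. Turyn, \emph{Character sums and difference sets}, Pacific J. Math. 15 (1965), 319--346.

\bibitem{Washington} L. Washington, \emph{Introduction to cyclotomic fields}, 2nd ed., Springer, 1997.

\bibitem{Weil} A. Weil, \emph{Sur les courbes alg\'ebriques et les vari\'et\'es qui s'en d\'eduisent},
Hermann, 1948.

\bibitem{Wielandt} H. Wielandt, \emph{Finite permutation groups}, Academic Press, 1964.

\end{thebibliography}

\end{document}
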